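\documentclass[a4paper,10pt]{amsart}
\usepackage{amsfonts,amssymb,amsthm,amsmath}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{example}[thm]{Example}
\numberwithin{thm}{section}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\expl}{Expl}
\DeclareMathOperator{\mob}{mob}
\newcommand{\ex}{\mathbf}
\newcommand{\Lag}[1]{Lag\left(#1\right)}
\newcommand{\dbar}{\bar\partial}
\newcommand{\abs}[1]{\left\lvert #1\right\rvert}
\newcommand{\an}{\mathsf a}

\title[Integral lagrangian correspondences]{Gopakumar--Vafa invariants of log Calabi--Yau 3-folds are integral lagrangian correspondences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
B. Parker showed that the Gromov--Witten invariants of a projective log Calabi--Yau 3-fold are holomorphic lagrangian cycles with rational coefficients, one for each genus. We prove that, in each curve class, an explicit multiple cover formula produces this infinite sequence of rational cycles from finitely many lagrangian cycles with integer coefficients. The simple normal crossing divisor and the contact data are arbitrary. Parker's two integrality conjectures for Gromov--Witten cycles follow.
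\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper proves a Gopakumar--Vafa formula for log Calabi--Yau 3-folds, as an equality of cycles. Let $X$ be a smooth projective 3-fold, $D$ a simple normal crossing divisor, and $\Omega$ a nowhere vanishing section of $K_X(D)$. The contact of a curve with $D$ is recorded by a list $\nu=(\nu_1,\dotsc,\nu_m)$ of nonzero integral vectors in the tropicalisation of $(X,D)$. Write $\nu_k$ as $\mu_k$ times a primitive vector, and put $\abs\nu:=\sum_k\mu_k$. The ends of such curves evaluate to a holomorphic symplectic space $\ex X^\nu$ of dimension $2m$.

The main theorem of \cite{P} represents the Gromov--Witten invariant counting connected curves of genus $g$, class $\beta$ and contact data $\nu$ by a canonical cycle
\[\eta_{g,\beta,\nu}\in\Lag{\ex X^\nu}\otimes\mathbb Q\ ,\]
where $\Lag{\ex X^\nu}$ is the free abelian group on the lagrangian subvarieties. That theorem treats one genus at a time. It does not control the denominators, and it allows new subvarieties to appear in every genus. We settle both points. Use the notation
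\[\eta_{\beta,\nu}(\hbar):=\sum_g\hbar^{2g-2+m}\eta_{g,\beta,\nu}\ ,\qquad [a]:=2\sin(a\hbar/2)\ .\]
Dividing $\nu$ by an integer only rescales the symplectic form on $\ex X^\nu$, so it does not change the group of lagrangian cycles.

\begin{thm}\label{main}
Let $(X,D)$ be a projective log Calabi--Yau 3-fold. There are unique lagrangian cycles with integer coefficients
\[n_{g,\beta,\nu}\in\Lag{\ex X^\nu}\ ,\qquad g\geq0\ ,\]
such that for all curve classes $\beta$ of positive degree and all contact data $\nu$,
\begin{equation}\label{GV}
\eta_{\beta,\nu}=\prod_{k=1}^m[\mu_k]\sum_{(\beta,\nu)=d(\beta',\nu')}(-1)^{\abs\nu-\abs{\nu'}}\,d^{m-1}\sum_{g\geq0}[d]^{2g-2}\,n_{g,\beta',\nu'}\ .
\end{equation}
For each $(\beta,\nu)$, only finitely many of the cycles $n_{g,\beta,\nu}$ are nonzero.
\end{thm}

The hypotheses are those of \cite[Theorem 5.11]{P}. The case $m=0$ is included, and for empty $D$ equation (\ref{GV}) is the usual Gopakumar--Vafa formula. The problem of finding such a formula is raised in \cite[Remark 5.18]{P}, where it is observed that the naive generalisation fails. Example \ref{sharp} shows that the integrality in Theorem \ref{main} is sharp.

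In Corollary \ref{integrality}, we deduce the rationality and integrality in $q^{1/2}=ie^{i\hbar/2}$ predicted by \cite[Conjectures 5.15 and 5.16]{P}. We also find that the connected invariants with at least two ends are Laurent polynomials in $q^{1/2}$. We do not obtain an explicit bound on the genus in Theorem \ref{main}, and we do not address the conjectures of \cite{P} about sheaves.

\

The proof identifies the coefficient of a lagrangian subvariety with a combination of counts of closed curves in a non-compact Calabi--Yau 3-fold. The difficulty is compactness: even after its ends are constrained, a curve can have components in any stratum of $D$.

Section \ref{counts section} collects the results that we quote. Section \ref{perturbation section} contains the main new construction. It is a deformation of the complex structure after which curves, of every genus and degree, meet $D$ only at their ends, provided that these ends lie in the smooth part of $D$. In Section \ref{support section}, we use this deformation to show that only finitely many subvarieties occur in $\eta_{\beta,\nu}$. In Section \ref{GV section}, we blow up $X$ along many parallel curves in $D$, apply the local Gopakumar--Vafa theorem of Doan, Ionel and Walpuski, and extract (\ref{GV}) using symmetric functions.

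\subsection{Gopakumar--Vafa integrality}

\

For closed symplectic 6-manifolds, the integrality predicted in \cite{GV} was proved by Ionel and T. Parker \cite{IP}, and the vanishing in high genus by Doan, Ionel and Walpuski \cite{DIW}. Rationality in $q$ also follows from the correspondence with stable pairs, proved with primary insertions by Pardon \cite{Pardon} for 3-folds with nef anticanonical bundle, and by Maulik and Ranganathan \cite{MR} for toric pairs.

The shape of (\ref{GV}) is familiar from the open string formula of Labastida, Mari\~no, Ooguri and Vafa; see \cite{LMV}, and \cite{Yu} for toric targets. For log Calabi--Yau surfaces, integrality conjectures were made by Gross, Pandharipande and Siebert \cite{GPS} and by Bousseau \cite{Bousseau}, and numerical formulas of this kind are proved for various classes of surfaces in \cite{Bousseau,BBvG,Schuler}.

We take from \cite{GPS,Bousseau} the idea of trading contact conditions for non-toric blowups, and from \cite{LMV} the use of symmetric functions. Our deformation is a relative of J. Lee's use of holomorphic $2$--forms to remove curves from K\"ahler surfaces; \cite{Lee}. To treat all genera at once, we use Zhang's genus bound \cite{Zhang}.

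\section{Local curve counts}\label{counts section}

\subsection{Lagrangian cycles}

\

Let $D_1,\dotsc,D_r$ be the components of $D$, let $e_1,\dotsc,e_r$ be the corresponding primitive vectors, and let $\ex X=\expl(X,D)$. Fix a K\"ahler form $\omega$ on $X$ with integral periods.

By a \emph{curve} in $\ex X$ we mean a connected stable exploded curve, with nonzero contact vector at each end, whose underlying map to $X$ is not constant. Its \emph{image} is its image in $X$, and its \emph{area} is the integral of $\omega$. Call an almost complex structure on $\ex X$ \emph{admissible} if it is $\dbar\log$ compatible and tamed by $\omega$; see \cite[Section 3]{cem}. We write $J_0$ for the given complex structure, and $\mathcal M_{g,\beta,\nu}(J)$ for the moduli stack of $J$--holomorphic curves with labelled ends.

Gromov--Witten invariants are unchanged by logarithmic modification; see \cite{egw} and \cite[Lemma 5.6]{P}, or \cite{AW} in the algebraic setting. So, given $\nu$, we can blow up strata and assume that
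\begin{equation}\label{model}\nu_k=\mu_ke_{j(k)}\ \text{ for all $k$,}\qquad\text{and}\qquad V:=\bigcup_kD_{j(k)}\ \text{ is smooth.}\end{equation}
For such contact data, the refined curve class used in \cite{P} is equivalent to its image $\beta\in H_2(X;\mathbb Z)$.

Let $Y$ be the smooth locus of $D$, and let $Y_j:=Y\cap D_j$. The residue of $\Omega$ is a holomorphic symplectic form $\sigma$ on $Y$. The interior of $\ex X^\nu$ is
\[Y^\nu:=\prod_k(Y_{j(k)},\mu_k\sigma)\ ,\]
and we identify lagrangian subvarieties of $\ex X^\nu$ with their restrictions to $Y^\nu$.

\begin{thm}[{\cite[Proposition 5.8, Theorem 5.11]{P}}]\label{Parker}
The set $Y^\nu\cap ev(\mathcal M_{g,\beta,\nu}(J_0))$ is a closed isotropic algebraic subset of $Y^\nu$. It supports a unique rational lagrangian cycle $\eta_{g,\beta,\nu}$ such that
\[\int_{\eta_{g,\beta,\nu}}\theta=\Big(\prod_k\mu_k\Big)\int_{[\mathcal M_{g,\beta,\nu}(J_0)]}ev^*\theta\]
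for every closed $2m$--form $\theta$ defined near $ev(\mathcal M_{g,\beta,\nu}(J_0))$.
\end{thm}

The factor $\prod_k\mu_k$ is the normalisation of \cite[Section 5.3]{P}. We will use two elementary facts.

\begin{lemma}\label{linear}
\begin{enumerate}
\item If $\sum_ka_k\,pr_k^*\sigma$ vanishes on a locally closed subvariety $W\subset Y^\ell$, and all $a_k>0$, then $\dim W\leq\ell$.
\item A general point $y$ of a lagrangian subvariety $L\subset Y^\nu$ has distinct coordinates, and $T_yL$ is transverse to some product of lines in the planes $T_{y_k}Y$.
\end{enumerate}
\end{lemma}
\begin{proof} The form in (1) is symplectic, which gives the bound. If two coordinates agreed on $L$, then (1) would give $\dim L\leq m-1$. Finally, a lagrangian subspace is transverse to one of the $2^m$ coordinate lagrangian subspaces; \cite[Section 41]{Arnold}.\end{proof}

\subsection{Properties of the virtual fundamental class}

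\

We use the following properties of the theory constructed in \cite{cem,vfc,gfgw}. A \emph{polydisc} $\Delta\subset Y^\nu$ is a product of $m$ embedded closed holomorphic discs.

\begin{enumerate}
\item[(V1)] \emph{Compactness.} For a compact smooth family of admissible structures, the holomorphic curves of bounded genus and area form a compact set; \cite{cem}.

\item[(V2)] \emph{Local counts.} Consider a compact open subset of the holomorphic curves with $ev\in\Delta$, and suppose that none of its members has $ev\in\partial\Delta$. Integrating a Thom form of $\Delta$ over the nearby part of the virtual fundamental class gives the \emph{count} of this subset. The count is additive, and depends only on a neighbourhood of the images of these curves. It is constant in deformations of the target, $J$ and $\Delta$ for which the total set of curves is compact and avoids $\partial\Delta$; \cite{vfc}. The same holds, with no $\Delta$, for curves with no ends and virtual dimension $0$.

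\item[(V3)] \emph{Gluing.} Suppose that a family of closed manifolds degenerates to $M_1\cup_VM_2$, with $V$ a smooth divisor. Let $\mathcal O$ be an open subset of the total space such that the curves of given genus and class in $\mathcal O$, lying in fibres, form a compact set of virtual dimension $0$ in each fibre. Their count in a smooth fibre is a sum over connected bipartite graphs $\gamma$, with a genus and class at each vertex and a contact order $a_e$ on each edge. To each vertex, attach the pushforward by $ev$ of the virtual class of connected curves in $(M_i,V)$ with image in $\mathcal O$. Then $\gamma$ contributes $\prod_ea_e/\abs{\Aut\gamma}$ times the intersection number of the product of these classes with the diagonal; \cite[equation (1)]{gfgw}.
\end{enumerate}

Invariance and gluing are usually stated for an entire moduli stack. They are proved using Kuranishi charts on an arbitrarily small neighbourhood of the curves being counted, and so apply to open and closed parts as stated here. We also use that the pushforward of a virtual class can be supported arbitrarily close to the image of $ev$.

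By Theorem \ref{Parker}, if no curve in $\mathcal M_{g,\beta,\nu}(J_0)$ evaluates to $\partial\Delta$, then
\begin{equation}\label{slice}\eta_{g,\beta,\nu}\cdot\Delta=\Big(\prod_k\mu_k\Big)\,\#\{f\in\mathcal M_{g,\beta,\nu}(J_0): ev(f)\in\Delta\}\ ,\end{equation}
where $\#$ indicates the count from (V2).

\begin{example}\label{cap}
Let $U$ be a bidisc and $\Sigma\subset U$ a coordinate disc. Blow up $U\times\mathbb P^1$ along $\Sigma\times0$, and work relative to $U\times\infty$. For $y\in\Sigma$, let $R_y$ be the strict transform of $y\times\mathbb P^1$. Consider connected covers of the spheres $R_y$ with $\ell$ ends. The virtual dimension is $\ell$, and the image of $ev$ in $U^\ell$ is the diagonal copy of $\Sigma$. So the pushforward of the virtual class vanishes for $\ell\geq2$. For $\ell=1$ and degree $a$,
\[\sum_g\hbar^{2g-1}ev_*[\mathcal M_g]=\frac{(-1)^{a-1}}{a\,[a]}\,\Sigma\ .\]
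This is the calculation of Bryan and Pandharipande \cite[Theorem 5.1]{BP}; in the exploded setting it is recorded in \cite[Example 5.20]{P}.
\end{example}

\subsection{Curves in closed manifolds}

\

\begin{thm}[{Zhang, \cite[Theorem 1.1]{Zhang}}]\label{genus}
In a compact almost Hermitian manifold, closed connected simple holomorphic curves of bounded area have bounded genus.
\end{thm}

The bound is uniform for a smooth family $J_t$, $t\in[0,1]$, on a closed manifold $M$. To see this, apply the theorem to $M\times S^2$ with the structure $J_{t(s)}\oplus i$, where $t:S^2\longrightarrow[0,1]$ is a smooth surjection.

Let $\mob$ be the M\"obius function, and define
\[\mathcal R:=\bigoplus_{g\geq0}\mathbb Z\,[1]^{2g-2}\subset\mathbb Q((\hbar))\ .\]
Elements of $\mathcal R$ are \emph{finite} sums.

\begin{thm}[Ionel--Parker, Doan--Ionel--Walpuski]\label{localGV}
Let $M$ be a closed symplectic $6$--manifold with a tame almost complex structure $J$, and let $O\subset M$ be an open subset on which $c_1$ vanishes. Suppose that all $J$--holomorphic curves in $O$ of area at most $\Lambda$ lie in one compact subset of $O$. Define
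\[F_A(\hbar):=\sum_g\hbar^{2g-2}\,\#\{\text{curves in $O$ of genus $g$ and class $A$}\}\ .\]
Then for each $A\in H_2(M;\mathbb Z)$ with area in $(0,\Lambda]$,
\[\sum_{A=dA'}\frac{\mob(d)}d\,F_{A'}(d\hbar)\in\mathcal R\ .\]
\end{thm}

This is the local form in which \cite[Section 3]{DIW} proves the Gopakumar--Vafa conjecture, and we indicate how to read it off. The curves in question form an open and closed subset of the space of connected holomorphic cycles of area at most $\Lambda$. By compactness of the space of cycles, this subset persists under a small perturbation of $J$, with the same counts. For generic $J$ it decomposes into finitely many clusters. By \cite[Proposition 3.54]{DIW}, which extends \cite[Lemma 8.2]{IP}, each cluster contributes, up to area $\Lambda$, a finite integral combination of the series of elementary clusters. These series have the form
\[\sum_{A,g}b_{A,g}\sum_{d\geq1}\frac1d[d]^{2g-2}t^{dA}\]
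with $b_{A,g}$ integers, finitely many of them nonzero for each $A$; \cite[Section 3]{IP}. M\"obius inversion then gives the statement above.

\section{Moving curves off the divisor}\label{perturbation section}

\begin{defn}[interior ends] A curve in $\ex X$ has interior ends if each of its ends has contact vector a positive multiple of some $e_j$, and evaluates to a point of $Y_j$. Call these points of $Y$ its endpoints. A curve with no ends has interior ends.
\end{defn}

The goal of this section is the following.

\begin{prop}\label{confinement}
Given a finite subset of $X$, there is a smooth family $J_t$, $t\in[0,1]$, of admissible structures starting at $J_0$, with the following properties.
\begin{enumerate}
\item Every $J_t$ equals $J_0$ on a fixed neighbourhood of the finite subset.
\item For $t>0$, the image of any $J_t$--holomorphic curve with interior ends meets $D$ exactly in its endpoints.
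\end{enumerate}
\end{prop}

To prove this, we attach a complex number, the period, to a curve with interior ends. Periods take only countably many values. We then construct almost complex structures, depending on $\epsilon\in\mathbb C$, for which a holomorphic curve with a nonconstant component in $D$ has period a positive integer multiple of $\epsilon$.

\subsection{Curves as maps to a torus bundle}

\

Let $E$ be the logarithmic tangent bundle, and let $\an:E\longrightarrow TX$ be the natural map. If $z_j$ is a local equation for $D_j$, then $z_j\partial_{z_j}$ is a canonical section of $E$ over $D_j$, killed by $\an$. We also call this section $e_j$. So a vector $u\in\mathbb Z^r$ defines an element of $E_x$ whenever $x\in D_j$ for all $j$ with $u_j\neq0$.

Let $s_j$ be the canonical section of $\mathcal O(D_j)$. Let $\mathcal T\longrightarrow X$ be the principal $(\mathbb C^*)^r$--bundle of tuples $(x,l_1,\dotsc,l_r)$ with $0\neq l_j\in\mathcal O(D_j)_x$, and define
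\[S:\mathcal T\longrightarrow\mathbb C^r\ ,\qquad S_j:=s_j(x)/l_j\ .\]
As $D$ has simple normal crossings, $S$ is a submersion. The torus permutes its fibres, and $\ker dS$ is equivariantly isomorphic to the pullback of $E$: locally, $z_j\partial_{z_j}$ corresponds to $z_j\partial_{z_j}+l_j\partial_{l_j}$.

For $I\subset\{1,\dotsc,r\}$, let $T_I$ be the fibre on which $S_j=0$ for $j\in I$ and $S_j=1$ otherwise. This is a $(\mathbb C^*)^I$--bundle over the corresponding open stratum of $X$. The action is generated by the $e_j$ with $j\in I$, and $\Omega$ defines an invariant holomorphic volume form on $T_I$. By Cartan's formula, $\iota_{e_j}\Omega$ is a closed $2$--form on $T_I$ for each $j\in I$.

The points of $\ex X$ whose tropical coordinates are $h\in[0,\infty)^r$ form a copy of $T_I$, where $I$ is the support of $h$. A holomorphic curve in $\ex X$ therefore determines a nodal curve $C$ and a map $f:C\longrightarrow X$, together with the following data. Write $C_v$ for the components of the normalisation of $C$, and $C_v^\circ$ for the complement of the special points.

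\begin{enumerate}
\item[(C1)] Each $C_v$ has a set $I(v)$ and a smooth lift $F_v:C_v^\circ\longrightarrow T_{I(v)}$ of $f$.
\item[(C2)] Each special point $p\in C_v$ has a vector $u_p\in\mathbb Z^r$ and a local coordinate $\zeta$ such that $\zeta^{-u_p}\cdot F_v$ extends smoothly over $p$ as a map to $\mathcal T$. The two branches of a node have opposite vectors, and their extensions agree at the node. At an end, $u_p$ is the contact vector.
\item[(C3)] Each $C_v$ has a position $h(v)\in[0,\infty)^r$ with support $I(v)$. If a node $p$ joins $C_v$ to $C_{v'}$, then $h(v)-h(v')\in\mathbb Ru_p$. If the curve has interior ends, then $h(v)\in\mathbb Ru_p$ for each end $p\in C_v$.
\end{enumerate}

For smoothness in (C2), note that an admissible structure induces a smooth almost complex structure on $X$, so $f$ is smooth on $C_v$. Moreover, by $\dbar\log$ compatibility, $\dbar\log$ of each fibre coordinate of the continuous map $\zeta^{-u_p}\cdot F_v$ is the pullback of a smooth form on $X$. Elliptic regularity then applies.

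Apart from the open conditions $h_j(v)>0$, the conditions in (C3) are linear equations with rational coefficients. So for any curve with interior ends, they also have an integral solution. From now on, $h$ denotes a choice of integral solution.

\subsection{Periods}

\

\begin{defn}[period] The period of data satisfying (C1)--(C3), with interior ends and $h$ integral, is
\[\Pi:=\sum_v\int_{C_v^\circ}F_v^*\,\iota_{h(v)}\Omega\ .\]
Here the maps $F_v$ need not be holomorphic.
\end{defn}

Near a special point, (C2) gives the following estimate of $E$--valued $1$--forms.
\begin{equation}\label{pole}dF_v=u_p\frac{d\zeta}\zeta+O(1)\end{equation}
So the integrand is $O(\abs\zeta^{-1})$, and the integral converges.

\begin{lemma}\label{countable} The set of all periods is countable.\end{lemma}

\begin{proof}
There are countably many choices of dual graph, genera, $I(v)$, $u_p$ and $h$, so fix one. Any two domains with this data are related by an orientation preserving diffeomorphism that matches the germs of the coordinates $\zeta$. We can therefore also fix the oriented surfaces $C_v$ and these coordinates.

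First, $\Pi$ is constant along any smooth path $F^s$ of maps satisfying (C1) and (C2). The derivative of such a path is a section $\xi$ of $f^*E$, which by (C2) is smooth on each $C_v$ and takes the same value on the two branches of a node. Remove small discs around the special points and apply Stokes' theorem to the closed form $\iota_{h(v)}\Omega$. Letting the discs shrink and using (\ref{pole}), which is uniform in $s$, we get
\[\frac{d\Pi}{ds}=-2\pi i\sum_v\sum_{p\in C_v}\Omega\big(h(v),\xi(p),u_p\big)\ .\]
The term at an end vanishes by (C3). The two terms at a node add up to $\Omega(h(v)-h(v'),\xi(p),u_p)$, which also vanishes by (C3).

Give our set of maps the topology of uniform convergence of $\zeta^{-u_p}\cdot F_v$ on fixed coordinate discs, and of $F_v$ elsewhere. This space is separable and metrisable, so it suffices to show that $\Pi$ is locally constant. A metric on $E$ gives a torus invariant family of metrics on the fibres of $S$, and hence an equivariant fibrewise exponential map. If $F'$ is close to $F$, then $F_v'$ and $F_v$ take nearby values in the same fibre of $S$ away from the discs. The same is true of $\zeta^{-u_p}\cdot F'_v$ and $\zeta^{-u_p}\cdot F_v$ on the discs, including at $\zeta=0$. So $F'=\exp_F\xi$ for a unique small section $\xi$ of $f^*E$, smooth on each $C_v$ and continuous at nodes. The path $\exp_F(s\xi)$ satisfies (C1) and (C2), so $F$ and $F'$ have the same period.
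\end{proof}

\subsection{The deformation}

\

\begin{lemma}\label{structure}
Let $\omega'$ be a smooth real $2$--form on $X$. For small $\epsilon\in\mathbb C$ there are admissible structures $J(\epsilon)$, depending smoothly on $\epsilon$, such that
\begin{equation}\label{twist}\Omega\big(e_j,v,J(\epsilon)v\big)=\epsilon\,\omega'\big(\an v,\an J(\epsilon)v\big)\end{equation}
for all $j$, all $x\in D_j$ and all $v\in E_x$. Moreover, $J(0)=J_0$, and $J(\epsilon)=J_0$ wherever $\omega'$ vanishes.
\end{lemma}

\begin{proof}
Given a small antilinear bundle map $A:TX\longrightarrow E$, define a complex structure on $E$ by
\[J_A:=(1+A\an)\,i\,(1+A\an)^{-1}=i-2iA(1+\an A)^{-1}\an\ .\]
The difference $J_A-i$ factors through $\an$, so it sends logarithmic $1$--forms to smooth $1$--forms on $X$. This is the criterion for $\dbar\log$ compatibility in \cite[Lemma 3.2]{cem}. The induced structure on $TX$ is $(1+\an A)i(1+\an A)^{-1}$, which is tamed by $\omega$ for small $A$.

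The real quadratic form $\xi\mapsto\omega'\big((1+\an A)\xi,(1+\an A)i\xi\big)$ on $TX$ is invariant under $\xi\mapsto i\xi$. So it equals $H_A(\xi,\xi)$ for a unique Hermitian form $H_A$, antilinear in the second variable. Choose Hermitian metrics on the bundles $\mathcal O(D_j)$, and let
\[\vartheta:=\sum_j\partial\log\abs{s_j}^2\ .\]
This is a smooth section of $E^*$, and $\vartheta(e_j)=1$ along $D_j$. As $\Omega$ is nowhere zero, there is a unique antilinear map $\Phi(A):TX\longrightarrow E$ such that
\[-2i\,\Omega\big(v,w,\Phi(A)\xi\big)=\vartheta(v)H_A(\an w,\xi)-\vartheta(w)H_A(\an v,\xi)\]
for all $v,w\in E$ and $\xi\in TX$. The map $\Phi$ is a fibrewise polynomial map of a vector bundle over the compact manifold $X$. By the implicit function theorem, for small $\epsilon$ the equation
\[A=\epsilon\,\Phi(A)\]
has a unique small solution, which is smooth on $X$ and in $\epsilon$. It vanishes if $\epsilon=0$, and wherever $\omega'=0$. Let $J(\epsilon):=J_A$ for this solution.

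To check (\ref{twist}), write $v=w+A\an w$, so that $J_Av=i(w-A\an w)$. Using $\vartheta(e_j)=1$ and $\an e_j=0$, we have
\[\Omega(e_j,v,J_Av)=-2i\,\Omega(e_j,w,A\an w)=\epsilon H_A(\an w,\an w)=\epsilon\,\omega'(\an v,\an J_Av)\ .\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{confinement}]
By the Poincar\'e lemma, $\omega$ is cohomologous to a form $\omega'$ that vanishes near the given finite subset. Apply Lemma \ref{structure} to $\omega'$. For a $J(\epsilon)$--holomorphic curve with interior ends, (\ref{twist}) says that $F_v^*\iota_{e_j}\Omega=\epsilon f^*\omega'$ for $j\in I(v)$. So its period is
\[\Pi=\epsilon\sum_v\Big(\sum_jh_j(v)\Big)\int_{C_v}f^*\omega\ .\]
Each term of the sum is a nonnegative integer, and is positive exactly when $f$ sends $C_v$ nonconstantly into $D$. By Lemma \ref{countable}, such a component can exist for only countably many $\epsilon$. These values have countably many arguments, so there is a small $\epsilon_0\neq0$ such that none of them lies in $(0,1]\epsilon_0$. Define $J_t:=J(t\epsilon_0)$.

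Now take a $J_t$--holomorphic curve with interior ends, where $t>0$. Each connected component $C'$ of $f^{-1}(D)$ is a special point or a union of contracted components, so $f(C')$ is a point $x$ in some $D_j$. We must show that $C'$ contains an end. Suppose that it does not. On a contracted component, the $j$th coordinates of the vectors $u_p$ are the winding numbers of a map $C_v^\circ\longrightarrow\mathbb C^*$, so they add up to $0$. They also add up to $0$ over the two branches of a node. It follows that they add up to $0$ over the branches of nonconstant components that meet $C'$. But there is at least one such branch, and on each of them this coordinate is the order of vanishing of $s_j\circ f$, which is positive. This contradiction shows that $x$ is an endpoint.
\end{proof}

Fix such a family $J_t$, and an area bound $\Lambda$. For $K\subset Y$, let $\mathcal C_t(K)$ be the set of $J_t$--holomorphic curves of any genus and area at most $\Lambda$, with interior ends and all endpoints in $K$.

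\begin{cor}\label{pieces}
There is a number $G$ with the following property. For $t>0$, the image of each curve in $\mathcal C_t(K)$ is a finite union of images of curves in $\mathcal C_t(K)$ of genus at most $G$, and its set of endpoints is the union of theirs.

In particular, if $t>0$ and $K$ is compact, the union $Q_t(K)$ of the images of all curves in $\mathcal C_t(K)$ is compact, and $Q_t(K)\cap D\subset K$.
\end{cor}

\begin{proof}
The image is a finite union of images of simple $J_t$--holomorphic maps to $X$ with smooth connected domain and area at most $\Lambda$. Theorem \ref{genus} bounds their genus, uniformly in $t$. By Proposition \ref{confinement}, they meet $D$ only at endpoints of the original curve, and each endpoint lies on one of them. Near a point of intersection, $\dbar\log$ compatibility shows that a local equation of $D$ pulls back to a holomorphic function times a nonvanishing smooth function. So each simple map defines a curve in $\mathcal C_t(K)$, with ends at the preimage of $D$. The last assertion follows from (V1).
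\end{proof}

\section{Finiteness of the support}\label{support section}

\begin{prop}\label{support}
For fixed $(\beta,\nu)$, only finitely many lagrangian subvarieties have a nonzero coefficient in $\eta_{\beta,\nu}$.
\end{prop}

\begin{proof}
We may assume that $m>0$. Take any family $J_t$ from Proposition \ref{confinement}, let $\Lambda=\omega(\beta)$, and let $G$ be as in Corollary \ref{pieces}. Let $Z_k\subset Y^\nu$ be the set of $y$ such that some curve in $\mathcal C_0(\{y_1,\dotsc,y_m\})$ of genus at most $G$ has $y_k$ as an endpoint. Put $Z:=\bigcap_kZ_k$.

Only finitely many moduli stacks are involved. So $Z_k$ is a finite union of inverse images of the isotropic sets from Theorem \ref{Parker} under maps of the form $y\mapsto(y_{l_1},\dotsc,y_{l_s})$, with $k$ among the indices. Hence $Z$ is a closed algebraic subset. On each irreducible component of $Z$, and for each $k$, we get a relation
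\[\sum_la_{kl}\,pr_l^*\sigma=0\qquad\text{with }a_{kl}\geq0\text{ and }a_{kk}>0\ .\]
Adding these relations and applying Lemma \ref{linear} gives $\dim Z\leq m$.

It now suffices to show that any $L$ with a nonzero coefficient in some $\eta_{g,\beta,\nu}$ lies in $Z$. Suppose that it does not. By Lemma \ref{linear}, there is a small polydisc $\Delta$, disjoint from $Z$, that meets $ev(\mathcal M_{g,\beta,\nu}(J_0))$ only at its centre, where it is transverse to $L$. By (V1), for small $t$ no curve in $\mathcal M_{g,\beta,\nu}(J_t)$ evaluates to $\partial\Delta$. By (\ref{slice}) and (V2), the count of curves evaluating to $\Delta$ is then nonzero. So there are $J_t$--holomorphic curves, with $t>0$ tending to $0$, whose evaluations converge to some $y\in\Delta$.

For each $k$, use Corollary \ref{pieces} to choose a piece of genus at most $G$ through the $k$th endpoint of each of these curves. By (V1), a subsequence of these pieces converges, and the limit shows that $y\in Z_k$. So $y\in Z\cap\Delta$, a contradiction.
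\end{proof}

\section{Gopakumar--Vafa invariants of log Calabi--Yau 3-folds}\label{GV section}

Fix $(\beta,\nu)$ with $\omega(\beta)>0$, a model satisfying (\ref{model}), and a lagrangian subvariety $L\subset Y^\nu$. Put $\Lambda:=4\omega(\beta)$. Whenever $(\beta,\nu)=d(\beta',\nu')$, let
\[c_{\beta',\nu'}(\hbar)\in\mathbb Q((\hbar))\]
be the coefficient of $L$ in $\eta_{\beta',\nu'}$. Let $W$ be the union of $L$ with all subvarieties that occur in these finitely many series. By Proposition \ref{support}, this is a finite union.

If $m=0$, then $L$ is a point. In that case $V$ and all the discs below are empty, no blowup or degeneration is needed, and the rest of the argument is unchanged.

\subsection{Isolating the coefficient of a lagrangian subvariety}

\

\begin{lemma}\label{general curves}
There are smooth ample curves $\Sigma_k\subset D_{j(k)}$, for $k=1,\dotsc,m$, with the following properties.
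\begin{enumerate}
\item The product $\prod_k\Sigma_k$ meets $L$ transversely at a smooth point $y$ of $W$, and $y_k\notin\Sigma_l$ for $l\neq k$.
\item Only countably many points are endpoints of curves in $\mathcal C_0(Y\cap\bigcup_k\Sigma_k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Holomorphic curves of area at most $\Lambda$ have bounded intersection number with $D$, so they have at most $\ell_0$ ends, for some $\ell_0$. Choose $\Sigma_k$ in a linear system $\abs{H_k}$ so ample that any $\ell_0$ distinct points impose independent conditions. For sufficiently ample $H_k$, Lemma \ref{linear} and Bertini's theorem give a choice satisfying (1). Condition (1) is open in the classical topology on $\prod_k\abs{H_k}$, if we let $y$ move. So it suffices to prove (2) for a very general choice.

Fix a genus, class and contact data, and specify which endpoints coincide. If there are $\ell$ distinct endpoints, they range over an algebraic subset of the configuration space of dimension at most $\ell$, by Theorem \ref{Parker} and Lemma \ref{linear}. Assign each of these $\ell$ points to one of the $\Sigma_k$. Requiring each point to lie on its assigned curve imposes $\ell$ independent conditions on $\prod_k\abs{H_k}$. The incidence variety therefore has dimension at most $\dim\prod_k\abs{H_k}$, and its general fibre over $\prod_k\abs{H_k}$ is finite. There are countably many choices of the discrete data, so (2) follows.
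\end{proof}

Let $J_t$ be a family from Proposition \ref{confinement} for the subset $\{y_1,\dotsc,y_m\}$. Let $\tau_k$ be a section of $H_k$ defining $\Sigma_k$, let $\tau_k'$ be a section that is nonzero at $y_k$, and put
\[\Sigma_k(c):=\{\tau_k=c\tau_k'\}\ .\]
For small $c$, this is a smooth connected curve. Complete $w_k:=\tau_k/\tau_k'$ to holomorphic coordinates $(w_k,z_k)$ on $Y$ centred at $y_k$.

Choose disjoint open balls $B_k\subset X$ around $y_k$, on which every $J_t$ equals $J_0$. Take them so small that $B_k\cap D$ lies in this coordinate chart and misses $\Sigma_l(c)$ for $l\neq k$ and small $c$. Define
\[\Delta_k(c):=\{w_k=c,\ \abs{z_k}\leq\rho\}\ ,\qquad U:=\bigcup_k\{\abs{w_k}<\delta,\ \abs{z_k}<\rho\}\ .\]
Choose $\rho$ so that $\Delta_k(0)\subset B_k$, the polydisc $\prod_k\Delta_k(0)$ meets $W$ only at $y$, and the circles $\partial\Delta_k(0)$ avoid the countable set from Lemma \ref{general curves}. Take $\delta$ small enough that $\bar U\subset B:=\bigcup_kB_k$, and that the above properties of $\Sigma_k(c)$ hold for $\abs c\leq\delta$.

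\begin{lemma}\label{no escape}
For $\delta$ and $t_1>0$ small enough, no curve in $\mathcal C_t(\bar U)$ with $0<t\leq t_1$ has an endpoint with $\abs{z_k}=\rho$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of such curves with $\delta\to0$ and $t\to0$. By Corollary \ref{pieces}, we can assume that their genus is bounded. By (V1), a subsequence converges to a curve in $\mathcal C_0(\bigcup_k\Delta_k(0))$ with an endpoint on some $\partial\Delta_k(0)$. This contradicts the choice of $\rho$.
\end{proof}

Fix such $\delta$ and $t_1$. Let $\lambda=(\lambda^1,\dotsc,\lambda^m)$ be a list of partitions with $\ell$ parts in total, and let $\beta'$ be a class of area at most $\Lambda$. Consider $J_{t_1}$--holomorphic curves of class $\beta'$ with one labelled end for each part. The end for a part $a$ of $\lambda^k$ has contact vector $ae_{j(k)}$, and is constrained to a disc $\Delta_k(c)$ with $\abs c<\delta$. Different ends may use different values of $c$. Define
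\[N_{\beta',\lambda}(\hbar):=\Big(\prod_k\prod_{a\in\lambda^k}a\Big)\sum_g\hbar^{2g-2+\ell}\,\#\{\text{such curves of genus }g\}\ .\]
By Lemma \ref{no escape} and (V2), this series is defined and is independent of the values of $c$.

If every $c$ is $0$, our choice of $\rho$ also lets us deform $t$ from $t_1$ to $0$. Then (\ref{slice}) gives, for $(\beta,\nu)=d(\beta',\nu')$,
\begin{equation}\label{one part}N_{\beta',\lambda}=c_{\beta',\nu'}\qquad\text{when each $\lambda^k$ has the single part $\mu_k/d$.}\end{equation}

\subsection{Non-toric blowups}

\

We first replace $J_{t_1}$ by a structure that is integrable near all of $D$. By Corollary \ref{pieces}, the set $Q_{t_1}(\bar U)\setminus B$ is compact and disjoint from $D$. Choose a smooth function $\psi:X\longrightarrow[0,1]$ equal to $1$ near this set and $0$ near $D$. Let $J'$ be the structure that equals $J_{\psi(x)t_1}$ at each point $x$, and define an open set
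\[O:=\big(B\cup\operatorname{int}\{\psi=1\}\big)\setminus(D\setminus U)\ .\]
Then $J'$ is tamed by $\omega$, equals $J_0$ near $D$, and equals $J_{t_1}$ on $O$. Moreover, $O\cap D=O\cap V=U$. By Proposition \ref{confinement}, we have the following.

\begin{enumerate}
\item[($*$)] The $J'$--holomorphic curves in $\expl(X,V)$ with image in $O$ and area at most $\Lambda$ are exactly the curves in $\mathcal C_{t_1}(U)$.
\end{enumerate}

In particular, the evaluation maps on these curves are proper over products of copies of $U$.

Choose an integer $n$ with $n\geq\mu_k$ for all $k$, and distinct numbers $c_1,\dotsc,c_n$ with $\abs{c_i}<\delta$. Let
\[b:\tilde X\longrightarrow X\]
be obtained by blowing up the curves $\Sigma_k(c_i)$ one after another, each regarded as a curve in the strict transform of $V$. Let $\tilde V\cong V$ be the final strict transform, and let $E_{ki}$ be the total transforms of the exceptional divisors. The map
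\[A\mapsto\big(b_*A,(A\cdot E_{ki})\big)\]
identifies $H_2(\tilde X;\mathbb Z)$ with $H_2(X;\mathbb Z)\oplus\mathbb Z^{mn}$.

Over $O$, the map $b$ is the blowup of disjoint discs in the polar divisor of $\Omega$. So $b^*\Omega$ has neither zeros nor poles on
\[\tilde O:=b^{-1}(O)\setminus\tilde V\ ,\]
and $c_1$ vanishes there.

We also need the usual degeneration of $\tilde X$. Blow up $V\times0\subset X\times\mathbb P^1$, and then blow up the surfaces $\Sigma_k(c_i)\times\mathbb P^1$ in the strict transform of $V\times\mathbb P^1$, in the same order as before. This gives a family $\mathcal X\longrightarrow\mathbb P^1$ with general fibre $\tilde X$. The fibre over $0$ is $X\cup_V\tilde P$, where $\tilde P$ is a blowup of a $\mathbb P^1$--bundle over $V$. Write $b:\mathcal X\longrightarrow X$ for the projection and $\mathcal V$ for the strict transform of $V\times\mathbb P^1$, and put $\mathcal O:=b^{-1}(O)\setminus\mathcal V$. Over a neighbourhood of the interior of each disc $\Delta_k(c_i)$, the pair $(\tilde P,V)$ is the model from Example \ref{cap}.

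As $J'$ is integrable near $V$, it lifts to $\mathcal X$ and to $\tilde X$, and $b$ is holomorphic. Let $\omega_1$ be a K\"ahler form on $\mathcal X$. For small $\kappa>0$, the lift is tamed by $b^*\omega+\omega_{\mathbb P^1}+\kappa\omega_1$. Let $\tilde\omega$ be the restriction of this form to $\tilde X$. Decreasing $\kappa$, we arrange two things:
\begin{itemize}
\item $\tilde\omega\geq\frac12b^*\omega$ on complex lines;
\item $0<\tilde\omega(A)\leq\Lambda/2$ for each of the finitely many classes $A$ satisfying
\begin{equation}\label{classes}b_*A=\beta\ ,\qquad A\cdot E_{ki}\geq0\ ,\qquad\sum_iA\cdot E_{ki}=\mu_k\ \text{ for all $k$.}\end{equation}
\end{itemize}

\begin{lemma}\label{compact}
Among holomorphic curves in fibres of $\mathcal X$ with $b^*\omega$--area at most $\Lambda$, the condition of having image in $\mathcal O$ is open and closed. Moreover, Theorem \ref{localGV} applies to $\tilde O\subset\tilde X$ with the area bound $\Lambda/2$.
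\end{lemma}

\begin{proof}
The condition is clearly open. Put $K:=\bigcup_{k,i}\Delta_k(c_i)$. By Corollary \ref{pieces} and Lemma \ref{no escape}, $Q_{t_1}(K)$ is a compact subset of $O$. We claim that it contains the image of $b\circ f$ for each of our curves $f$ in $\mathcal O$.

As $U$ contains no compact curves, no nonconstant component of $b\circ f$ lies in $D$. In a smooth fibre, every compact curve contracted by $b$ to a point of $U$ meets $\tilde V$, so $b\circ f$ is not constant. Also, every point of $\tilde O$ over $D$ lies over $K$. In the special fibre, the only irreducible compact curves in $\tilde P\cap\mathcal O$ are the spheres $R_{y'}$ with $y'\in K\cap U$. Contact orders match along $V$, so again $b\circ f$ is not constant and meets $D$ only in $K$. In both cases, the simple curves underlying $b\circ f$ belong to $\mathcal C_{t_1}(K)$, which proves the claim.

A limit of such curves therefore has image in $b^{-1}(O)$, and has intersection number $0$ with $\mathcal V$. It has no nonconstant component in $\mathcal V$, because such a component would lie in a copy of $U$. The structure is integrable near $\mathcal V$, so positivity of intersections shows that the limit misses $\mathcal V$. Hence the condition is closed.

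Finally, consider curves in $\tilde O$ of $\tilde\omega$--area at most $\Lambda/2$. Their $b^*\omega$--area is at most $\Lambda$. By Theorem \ref{genus}, their images are unions of images of such curves of bounded genus. These form a compact set, by Gromov compactness and the closedness just proved. So all the images lie in one compact subset of $\tilde O$.
\end{proof}

Let $F_A$ be the resulting series counting curves in $\tilde O$. Introduce variables $x_k=(x_{k1},\dotsc,x_{kn})$, and write $x^A:=\prod_{k,i}x_{ki}^{A\cdot E_{ki}}$. For $(\beta,\nu)=d(\beta',\nu')$, define
\[F_{\beta',\nu'}(\hbar;x):=\sum_AF_A(\hbar)\,x^A\ ,\]
where the sum is over classes satisfying (\ref{classes}) with $\beta'$ and $\mu_k/d$ in place of $\beta$ and $\mu_k$. For a partition $\alpha$, let $p_\alpha=\prod_{a\in\alpha}p_a$ be the product of power sums, and let $\mathfrak z(\alpha):=\abs{\Aut\alpha}\prod_{a\in\alpha}a$.

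\begin{prop}\label{blowup formula} With the sum over lists of partitions $\lambda^k$ of $\mu_k/d$,
\[F_{\beta',\nu'}(\hbar;x)=\sum_\lambda N_{\beta',\lambda}(\hbar)\prod_{k=1}^m\left(\frac{p_{\lambda^k}(x_k)}{\mathfrak z(\lambda^k)}\prod_{a\in\lambda^k}\frac{(-1)^{a-1}}{[a]}\right)\ .\]
\end{prop}

\begin{proof}
The class $b_*A$ and the numbers $A\cdot E_{ki}$ make sense for curves in any fibre of $\mathcal X$, and are locally constant. By Lemma \ref{compact}, we can compute $F_A$ using (V3).

A vertex in $\tilde P$ represents covers of the spheres $R_{y'}$ over one disc $\Delta_k(c_i)$. By Example \ref{cap}, a graph contributes only if each such vertex has exactly one edge. As the graph is connected, it then has exactly one vertex in $X$. The contact orders of the edges attached over the discs $\Delta_k(c_1),\dotsc,\Delta_k(c_n)$ form a partition $\lambda^k$ of $\mu_k/d$.

Label the edges, and divide by $\prod_k\abs{\Aut\lambda^k}$ to compensate. An edge of order $a$ over $\Delta_k(c_i)$ constrains the corresponding end in $X$ to that disc. Including the factor $a$ from (V3), it has weight
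\[\frac{(-1)^{a-1}}{[a]}\,x_{ki}^a\ .\]
By ($*$) and (V2), the constrained curves in $X$ contribute $N_{\beta',\lambda}/\prod_k\prod_{a\in\lambda^k}a$, whichever discs are chosen. Summing over $i$ for each edge replaces $x_{ki}^a$ by $p_a(x_k)$. The powers of $\hbar$ agree, because the exponent of $\hbar$ is minus the Euler characteristic of the punctured curve, which is additive.
\end{proof}

\subsection{Gopakumar--Vafa invariants as lagrangian correspondences}

\

\begin{thm}\label{inverse}
The series
\[n_{\beta,\nu}(\hbar):=\frac1{\prod_k[\mu_k]}\sum_{(\beta,\nu)=d(\beta',\nu')}\mob(d)\,(-1)^{\abs\nu-\abs{\nu'}}\,d^{m-1}\,\eta_{\beta',\nu'}(d\hbar)\]
is a finite sum of lagrangian subvarieties with coefficients in $\mathcal R$.
\end{thm}

\begin{proof}
By Proposition \ref{support}, it suffices to show that the coefficient of our arbitrary subvariety $L$ is in $\mathcal R$. Consider
\[\Psi(x):=\sum_{(\beta,\nu)=d(\beta',\nu')}\frac{\mob(d)}d\,F_{\beta',\nu'}(d\hbar;x^d)\ ,\]
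where $x^d$ means that each variable is raised to the power $d$. For $A$ satisfying (\ref{classes}), the coefficient of $x^A$ in $\Psi$ is
\[\sum_{A=dA'}\frac{\mob(d)}d\,F_{A'}(d\hbar)\ ,\]
which is in $\mathcal R$ by Lemma \ref{compact} and Theorem \ref{localGV}. By Proposition \ref{blowup formula}, $\Psi$ is symmetric and homogeneous of degree $\mu_k$ in each set of variables $x_k$. So $\Psi$ is a combination of products of monomial symmetric polynomials, with coefficients in $\mathcal R$.

For $a\leq n$, the $p_\alpha$ with $\alpha$ a partition of $a$ form a rational basis for the symmetric polynomials of degree $a$ in $n$ variables. In this basis, the coefficient of $p_a/a$ in a polynomial is its Hall inner product with $p_a$. This is an integer if the polynomial has integer coefficients; \cite[Chapter I, Section 4]{Macdonald}. It follows that the coefficient of $\prod_kp_{\mu_k}(x_k)/\mu_k$ in $\Psi$ belongs to $\mathcal R$.

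We compute this coefficient from Proposition \ref{blowup formula}. As $p_\alpha(x^d)=p_{d\alpha}(x)$, only the term in which each $\lambda^k$ has the single part $\mu_k/d$ contributes. For this term, $\mathfrak z(\lambda^k)=\mu_k/d$, and replacing $\hbar$ by $d\hbar$ turns $[\mu_k/d]$ into $[\mu_k]$. Using (\ref{one part}), we obtain
\[\frac1{\prod_k[\mu_k]}\sum_{(\beta,\nu)=d(\beta',\nu')}\mob(d)\,(-1)^{\abs{\nu'}-m}\,d^{m-1}\,c_{\beta',\nu'}(d\hbar)\in\mathcal R\ .\]
This is $(-1)^{\abs\nu-m}$ times the coefficient of $L$ in $n_{\beta,\nu}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $\phi_{\beta,\nu}:=(-1)^{\abs\nu}\eta_{\beta,\nu}/\prod_k[\mu_k]$. The definition of $n_{\beta,\nu}$ reads
\[(-1)^{\abs\nu}n_{\beta,\nu}(\hbar)=\sum_{(\beta,\nu)=d(\beta',\nu')}\mob(d)\,d^{m-1}\phi_{\beta',\nu'}(d\hbar)\ .\]
By M\"obius inversion, this system of equations is equivalent to
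\[\phi_{\beta,\nu}(\hbar)=\sum_{(\beta,\nu)=d(\beta',\nu')}(-1)^{\abs{\nu'}}\,d^{m-1}\,n_{\beta',\nu'}(d\hbar)\ .\]
By Theorem \ref{inverse}, there is a unique finite expansion $n_{\beta,\nu}=\sum_g[1]^{2g-2}n_{g,\beta,\nu}$ with $n_{g,\beta,\nu}\in\Lag{\ex X^\nu}$. Substituting it gives (\ref{GV}), and the equivalence of the two systems gives uniqueness.
\end{proof}

\subsection{Integrality of generating functions}

\

Let $Z_{\beta,\nu}$ be the coefficient of $t^\beta$, with contact data $\nu$, in the partition function $Z_{GW}=\exp\eta$ of \cite[Section 5.3]{P}. It counts possibly disconnected curves with no constant connected components.

\begin{cor}\label{integrality}
Make the change of variables $q^{1/2}=ie^{i\hbar/2}$.
\begin{enumerate}
\item For $m\geq1$, the series $i^{\abs\nu-m}\eta_{\beta,\nu}$ is a finite sum of lagrangian subvarieties whose coefficients are rational functions of $q^{1/2}$ with Laurent expansions in $\mathbb Z((q^{1/2}))$.
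\item For $m\geq2$, these coefficients are Laurent polynomials.
\item The conclusion of (1) holds for $i^{\abs\nu-m}Z_{\beta,\nu}$, for all $m\geq0$.
\end{enumerate}
The substitution $q^{1/2}\mapsto q^{-1/2}$ multiplies all these coefficients by $(-1)^{\abs\nu-m}$, and $q^{1/2}\mapsto-q^{-1/2}$ multiplies them by $(-1)^m$.
\end{cor}

\begin{proof}
We have
\[i^{a-1}[a]=(-1)^aq^{-a/2}\big(1-(-q)^a\big)\ ,\qquad[d]^2=-(-q)^{-d}\big(1-(-q)^d\big)^2\ .\]
The second expression is a unit in $\mathbb Z((q))$, so (1) follows from (\ref{GV}). Each $d$ in (\ref{GV}) divides every $\mu_k$, so any two factors $[\mu_k]$ cancel the denominator $[d]^2$. This proves (2).

The part of $Z_{GW}$ with contact data $\nu$ is a sum, over partitions of the set of ends, of products of connected series with at least one end, all multiplied by $\exp\sum_\beta t^\beta\eta_{\beta,\emptyset}$. Expand $n_{\beta,\emptyset}=\sum_la_{\beta,l}(-q)^l$ in $\mathbb Z((q))$. The case $m=0$ of (\ref{GV}) gives
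\[\exp\sum_\beta t^\beta\eta_{\beta,\emptyset}=\prod_{\beta,l}\big(1-(-q)^lt^\beta\big)^{-a_{\beta,l}}\ ,\]
which has integer coefficients. There are finitely many effective classes of bounded degree, so each coefficient of $t^\beta$ here is a polynomial in finitely many rational functions of $q$. This proves (3).

Both substitutions fix $[d]^2$. The first multiplies $i^{a-1}[a]$ by $(-1)^{a-1}$, and the second multiplies it by $-1$.
\end{proof}

Part (3) proves \cite[Conjecture 5.15]{P}, with the symmetry stated there understood up to the signs above. Part (1) proves \cite[Conjecture 5.16]{P}, and needs no hypothesis on the other curves in $X$.

\begin{example}\label{sharp}
Let $X$ be toric with its toric boundary. Take three contact vectors with sum zero that span a plane, and suppose that $\gcd(\mu_1,\mu_2,\mu_3)=1$. By \cite[Example 5.19]{P},
\[\eta_{\beta,\nu}=\big[\,\abs{\nu_1\wedge\nu_2}\,\big]\,L\]
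for a single lagrangian subvariety $L$.

For $\nu_1=(1,0,0)$ and $\nu_2=(1,2,0)$, we get the series $[2]L$, which is the counterexample to naive integrality in \cite[Remark 5.18]{P}. Here $(\mu_1,\mu_2,\mu_3)=(1,1,2)$, so (\ref{GV}) holds with $n_0=L$ and all other $n_g$ zero.

For $\nu_1=(1,0,0)$ and $\nu_2=(1,2s+1,0)$ with $s\geq0$, all three vectors are primitive, and
\[n_{\beta,\nu}=\frac{[2s+1]}{[1]^3}\,L\ .\]
The quotient $[2s+1]/[1]$ is an integral polynomial in $[1]^2$ of degree $s$, with leading coefficient $(-1)^s$. So these coefficients form a basis of $\mathcal R$, and Theorem \ref{inverse} fails for every proper subgroup of $\mathcal R$.
\end{example}

\begin{example}
For a check involving multiple covers, take $\nu=2\nu'$ with $\nu_1'=(1,0,0)$, $\nu_2'=(0,1,0)$ and $\nu_3'=(-1,-1,0)$. We work in homology, where $\eta_{\beta',\nu'}=[1]L$.

The genus $0$ curves with contact data $\nu$ are $\zeta\mapsto(a\zeta^2,b(1-\zeta)^2,c)$. They are determined by their endpoints, and these sweep out a translate of $L$. As $\prod_k\mu_k=8$, the genus $0$ term of $\eta_{\beta,\nu}$ is $8\hbar L$. The vertex formula of \cite[Theorem 1.1]{3d} then gives $\eta_{\beta,\nu}=2[4]L$. (So for divisible contact data, the formula quoted in Example \ref{sharp} acquires an extra factor.) We find
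\[n_{\beta,\nu}=\frac{2[4]+4[2]}{[2]^3}\,L=\frac2{[1]^2}\,L\ .\]
The pole at $\hbar=\pi$ cancels only because of the sign and the factor $d^{m-1}$ in (\ref{GV}).
\end{example}

\end{document}
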